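# Noise prevents bubble collapse in the two-dimensional Landau–Lifshitz–Gilbert equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hocquet proved that noise preserving corotational symmetry makes the harmonic map flow into $S^2$ blow up with positive probability. He conjectured that blow-up has probability zero once the noise can also turn the bubble. For the stochastic Landau–Lifshitz–Gilbert equation with nondegenerate noise, we prove that almost surely no singularity consists of a single degree-one bubble. No symmetry or smallness is assumed. In the equivariant class we obtain global smoothness, almost surely, for data of any energy.

## 1. Results

For maps $u$ from a two-dimensional domain to $S^2\subset\mathbb R^3$, consider
$$du=\big(\alpha\,\mathcal T(u)+\beta\,u\times\mathcal T(u)\big)dt+\circ\, dW\times u,\qquad \mathcal T(u)=\Delta u+|\nabla u|^2u. \tag{1}$$
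Here $\alpha>0$, $\beta\in\mathbb R$, and $W=\sum_k b_k(x)W_k(t)$, with independent Brownian motions $W_k$ and $\sum_k\|b_k\|_{C^m}^2<\infty$ for every $m$. The case $\beta=0$ is the stochastic harmonic map flow.

Let $E(u)=\frac12\int|\nabla u|^2$, and let $T$ be the maximal time of smoothness. If $T<\infty$, the energy measures converge as $t\uparrow T$. The atoms of the limit are the *singular points*, and their masses are multiples of $4\pi$. A singular point is *simple* if its mass is $4\pi$.

**Previous results.**

- Hocquet [H2] and Goldys–Jiao–Melcher [GJM] developed Struwe's theory [St] for (1). The best known regularity threshold is the deterministic one, $4\pi$ [GJM].
- Without noise, blow-up occurs [CDY] and is stable in the corotational class [RS]. It also occurs without symmetry [DPW] and for $\beta\neq0$ [XZ, WZZ]. All finite-time singular points that I know of are simple.
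- Van den Berg and Williams [BW] predicted, by formal asymptotics and numerics, that blow-up has codimension one. Codimension-one families of blow-up solutions are constructed in [DPW, XZ]. These constructions say nothing about arbitrary solutions.
- Hocquet [H1] proved blow-up with positive probability for corotational noise. In his last closing remark he conjectured that blow-up has probability zero for general noise, and already in the equivariant class.

Call the noise *nondegenerate at* $(x,m,\pm)$, where $m\in S^2$, if the vectors
$$\partial_1b_k(x)\times m\ \pm\ m\times(\partial_2b_k(x)\times m),\qquad k\ge1,$$
span $m^\perp$. On $\mathbb R^2/2\pi\mathbb Z^2$, the twelve fields $e_i\cos x_j$, $e_i\sin x_j$ are nondegenerate everywhere.

**Theorem 1.** *On the flat torus, let the noise be nondegenerate at every $(x,m,\pm)$. For every smooth initial map, almost surely on $\{T<\infty\}$, every singular point has mass at least $8\pi$.*

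*In particular, if $E(u_0)<8\pi$ and $W$ is replaced by $\varepsilon W$, then $\mathbb P(T\le t)\to0$ as $\varepsilon\downarrow0$, for every $t$.*

A map $X$ from the unit disc to $\mathbb R^3$ is *equivariant* if $X(e^{i\theta}z)$ is the rotation of $X(z)$ by $\theta$ about $e_3$.

**Theorem 2.** *On the unit disc, impose $u=u_0$ on the boundary. Let the $b_k$ be equivariant and supported in a fixed compact subset of the open disc. Suppose the numbers $\partial_z(b_k^1+ib_k^2)(0)$ span $\mathbb C$ over $\mathbb R$. Then $T=\infty$ almost surely, for every smooth equivariant $u_0$.*

Thus two Brownian motions of arbitrarily small amplitude remove the Chang–Ding–Ye singularity. For Hocquet's corotational noise, the numbers in Theorem 2 are all imaginary. Without symmetry, I do not exclude singular points of mass $8\pi$ or more, and that part of the conjecture remains open.

**Method.** The scale and angle of the bubble form one complex number $p(t)$, and collapse means that $p$ hits $0$. Proposition 8 shows that every solution with one small bubble obeys a closed nonlocal equation for $p$. On a time interval of length $h$ its error is about $h^{7/4}$, while the noise contributes $h^{3/2}$. Collapse then occurs in one of two regimes, and each is shown to be a null event.

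Nonlocal equations of this type appear in the formal analysis [BHK] and in the constructions [DPW, WZZ]. The use of small antiholomorphic energy follows Song–Waldron [SW]; see also [HLS].

## 2. Preliminaries

### Pathwise form

We use the Doss–Sussmann transformation, as in [GJM]. Let $R(t,x)\in SO(3)$ solve $dR=\circ\,dW\times R$ with $R(0)=I$. Put $R_{t,s}=R(t)R(s)^{-1}$ and $W_{t,s}=W(t)-W(s)$. The standard rough path estimates [FH] give, almost surely on bounded time intervals and for every $\delta>0$,
$$\|W_{t,s}\|_{C^2}\le C_\delta|t-s|^{1/2-\delta},\qquad \|R_{t,s}-I-W_{t,s}\times\|_{C^2}\le C_\delta|t-s|^{1-\delta}. \tag{2}$$

Given a *base time* $t_0$, set $v=R_{t,t_0}^{-1}u$ and $A_j\times=R_{t,t_0}^{-1}\partial_jR_{t,t_0}$. Let $i$ act on tangent vectors as $v\times$, and put $\gamma=\alpha+i\beta$. Then
$$v_t=\gamma(\mathcal T(v)+f),\qquad f=2(A_j\cdot v)\,i\,\partial_jv+O(|A|^2+|\nabla A|). \tag{3}$$
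Note that $|v_t|=|\gamma||\mathcal T(u)|$ for every base time. Standard quasilinear parabolic theory [Am, GJM] gives a unique adapted maximal solution. For $t>0$, $v$ is $C^1$ in time and smooth in space.

Let $\psi=\psi[v]=\partial_1v+v\times\partial_2v$. With $D$ the covariant derivative and $\operatorname{Jac}$ the Jacobian,
$$D_t\psi=D_1v_t+iD_2v_t,\qquad \mathcal T(v)=D_1\psi-iD_2\psi,\qquad |\psi|^2=|\nabla v|^2-2\operatorname{Jac}v. \tag{4}$$

### Singular points

Suppose $T<\infty$. Since
$$\tfrac d{dt}E(v)\le-\tfrac\alpha2\|\mathcal T(v)\|_2^2+C\|f\|_2^2, \tag{5}$$
the energy is bounded and the *dissipation* $\iint|\mathcal T(u)|^2$ is finite. Let $\chi$ be a cutoff at scale $r\le1$. Over a time interval of length $O(r^2)$ with dissipation $\mathcal D$, integration by parts shows that
$$\textstyle\int\chi^2|\nabla v|^2\ \text{ and }\ \int\chi^2|\psi|^2\ \text{ change by }O(\mathcal D+\mathcal D^{1/2}). \tag{6}$$
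So both densities converge as measures when $t\uparrow T$. Their atoms at $x$ are the limits, as $r\to0$, of their integrals over $B_r(x)$ at times $T-t=O(r^2)$.

There is at least one singular point, by Struwe's argument [St, GJM]. Indeed, without atoms the local Ladyzhenskaya inequality gives $\iint|\nabla v|^4+|\nabla^2v|^2<\infty$. Then
$$\tfrac d{dt}\|\mathcal T(v)\|_2^2\lesssim(1+\|\nabla v\|_4^4)(1+\|\mathcal T(v)\|_2^2)+\|\nabla^2v\|_2^2$$
bounds $v$ in $H^2$, and the solution continues. On the disc there are no boundary terms, since $\mathcal T(v)=0$ on the boundary.

We use the energy identity [Q, DT]. It states that a sequence of maps with bounded energy and $\|\mathcal T\|_2\to0$ subconverges to a harmonic map, strongly in $H^1_{\rm loc}$ off a finite set. The lost energy is that of finitely many harmonic spheres, obtained as rescaled limits. Each sphere is holomorphic or antiholomorphic and has energy $4\pi|\deg|$.

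Apply this at scale $\sqrt{T-t_n}$, at times $t_n\uparrow T$ with $(T-t_n)\|\mathcal T(u(t_n))\|_2^2\to0$. It follows that masses are multiples of $4\pi$, and that a simple point carries one sphere of degree $\pm1$. After reflecting the domain if necessary, the degree is $+1$ and $|\psi|^2$ has no atom there.

### Admissible families

Fix a small $\varepsilon_0$, depending only on $\gamma$. Consider a family $\mathcal K$ of pathwise solutions on $B_1\times[0,T)$, where $T\in[1,2]$ depends on the member. Call it *admissible* if:

- **(A1)** (2) holds with uniform constants, and $\|R_{t,s}-I\|_{C^2}\le\varepsilon_0$.
- **(A2)** At all times, $\int_{B_1}|\psi[u]|^2$, $E(u;B_1\setminus B_{1/4})$ and $|E(u;B_1)-4\pi|$ are at most $\varepsilon_0$.
- **(A3)** The total dissipation is at most $\varepsilon_0$. The dissipation over a time interval tends to zero uniformly with its length.

Below, constants and $o(1)$ terms are uniform over $\mathcal K$. The exponent $\delta>0$ is arbitrarily small, and constants may depend on it.

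## 3. Structure of an admissible solution

**Lemma 3.** *For a cutoff $\chi(x,t)$ vanishing near the parabolic boundary of a cylinder,*
$$\sup_t\int\chi^2|\psi|^2+\iint\chi^2\big(|v_t|^2+|\nabla\psi|^2\big)\lesssim\iint\big(|\nabla\chi|^2+|\chi\chi_t|\big)|\psi|^2+\iint\chi^2|f|^2 .$$

*Proof.* Pair the first identity in (4) with $\chi^2\psi$, and use $\mathcal T(v)\cdot v_t=\alpha|\mathcal T(v)|^2+O(|\mathcal T(v)||f|)$. This bounds everything except $\nabla\psi$. Commuting derivatives gives
$$|\mathcal T(v)|^2=|D\psi|^2+\tfrac12(|\nabla v|^2-|\psi|^2)|\psi|^2+\operatorname{div}O(|\psi||D\psi|).$$
Also $|\nabla\psi|^2\le|D\psi|^2+|\nabla v|^2|\psi|^2$. Finally, the Sobolev inequality for $\chi|\psi|^2$ gives $\int\chi^2|\psi|^4\lesssim\varepsilon_0\int(\chi^2|\nabla\psi|^2+|\nabla\chi|^2|\psi|^2)$, which is absorbed. ∎

For $x\in B_{3/4}$, $t\in[\frac12,T]$ and $r\le\frac18$, let $P_r=B_r(x)\times(t-r^2,t)$. With base time $t$, define
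$$N(r)=\Big(\frac1{|P_r|}\iint_{P_r}|\psi|^2\Big)^{1/2},\qquad F(r)=r+r^{2/3}[W]_{C^{1/3}([t-r^2,t];C^2)}.$$
By (2), $|A|+|\nabla A|\lesssim F(r)\lesssim r^{1-\delta}$ on $P_r$.

**Lemma 4.** *Take a sequence of admissible solutions, centres $(x_n,t_n)$, radii $r_n\to0$, numbers $\kappa_n>0$, and a fixed $\rho\ge1$. Rescale $P_{\rho r_n}$ to $P_\rho$. Assume that:*

- *the dissipation in $P_\rho$ tends to $0$;*
- *the energy on compact subsets of $B_\rho\setminus\{0\}$ tends to $0$, uniformly in time;*
- *$N(\rho r_n)+\sup_{P_{\rho r_n}}(|A|+|\nabla A|)\lesssim\kappa_n$.*

*(a) Along a subsequence, $\Psi_n(y,s)=\kappa_n^{-1}\psi(x_n+r_ny,t_n+r_n^2s)$ converges in $L^2(P_{\rho'})$ for every $\rho'<\rho$, and weakly on each time slice. The limit takes values in a fixed tangent plane $m^\perp\cong\mathbb C$ and solves $\Psi_s=\gamma\Delta\Psi$.*

*(b) Suppose also that the solutions lie in one admissible family, $\rho>1$, and $F(\rho r_n)\lesssim\kappa_n$. Then the dissipation in $B_{o(r_n)}(x_n)\times(t_n-r_n^2,t_n)$ is $o(\kappa_n^2r_n^2)$.*

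*Proof.* (a) The rescaled maps $v_n$ subconverge in $L^2$ to a constant $m$. The rescaled forcing, divided by $r_n\kappa_n$, is $O(|\nabla v_n|+r_n)$. By Lemma 3, on $P_{\rho'}$ the field $\Psi_n$ is bounded in $L^\infty L^2\cap L^2H^1$, and $V_n=\partial_sv_n/(r_n\kappa_n)$ is bounded in $L^2$. We have
$$\psi_t=\partial_1v_t+\partial_2(v\times v_t)+2v_t\times\partial_2v,\qquad v\times\mathcal T(v)=\partial_1(v\times\psi)+\partial_2\psi .$$
The first identity bounds $\partial_s\Psi_n$ in $L^2H^{-2}$, so the Aubin–Lions lemma gives the convergence. Off the axis $y=0$, the identities pass to the limit as $\Psi_s=(\partial_1+i\partial_2)V$ and $V=\gamma(\partial_1-i\partial_2)\Psi$. Since $\nabla\Psi\in L^2$, a logarithmic cutoff removes the axis.

(b) Split $(-1,0)$ into intervals of length $\theta$. On each, apply Lemma 3 on the interval doubled backwards, with a base time inside it. This change of base time alters $|\psi|$ by $O(\kappa_n)$ and makes $|A|+|\nabla A|\lesssim\theta^{1/3}\kappa_n$. In space, use a logarithmic cutoff between the radii $\varepsilon$ and $\sqrt\varepsilon$. Since $\Psi$ is bounded on $P_{\rho'}$, summing gives
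$$\limsup_n\int_{-1}^0\!\int_{B_\varepsilon}|V_n|^2\lesssim|\log\varepsilon|^{-1}+\varepsilon/\theta+\theta^{2/3}.$$
Let $\varepsilon\to0$, then $\theta\to0$. ∎

**Lemma 5.** *We have $N(r)\lesssim r^{-\delta}$. For any base time,*
$$\sup_{t-r^2<s<t}\int_{B_r(x)}|\psi(s)|^2+\iint_{P_r}\big(|v_t|^2+|\nabla\psi|^2\big)\lesssim r^{2-\delta}.$$
*For $\delta=\frac12$ the constant depends only on $\gamma$.*

*Proof.* We may assume $t<T$. There is $C_0$ such that, for each small $\theta$, some $\varepsilon>0$ has the following property. If $r$, the dissipation in $P_r$, and $E(u(t);B_r\setminus B_{\varepsilon r})$ are at most $\varepsilon$, then
$$N(\theta r)\le C_0(N(r)+1).$$
Otherwise (6) and Lemma 4(a), with $\kappa_n=N(r_n)+1$, would contradict the interior estimate for $\Psi_s=\gamma\Delta\Psi$.

By (A3) and the energy bound, these conditions fail at only boundedly many of the radii $\theta^j/8$. At those, use $N(\theta r)\le\theta^{-2}N(r)$. Iterating with $\theta^{-\delta}\ge C_0+1$ gives $N(r)\lesssim r^{-\delta}$, and Lemma 3 gives the rest. For one fixed $\delta$, the dissipation condition is automatic if $\varepsilon_0$ is small. ∎

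Let $\Pi(w)=(2\operatorname{Re}w,2\operatorname{Im}w,1-|w|^2)/(1+|w|^2)$. Every holomorphic map of degree one has the form $O\,\Pi(\lambda/(z-q))$ with $O\in SO(3)$. We call it a *bubble* of scale $\lambda$ and centre $q$.

**Lemma 6.** *For each $t\in[\frac12,T)$ there is a bubble $U^\sharp$, with centre $q^\sharp\in B_{2/5}$ and scale $\lambda^\sharp$, such that on $B_{1/2}$*
$$|u(t)-U^\sharp|\lesssim(|z-q^\sharp|+\lambda^\sharp)^{1-\delta}.$$
*Moreover, $\lambda^\sharp$ and $\sup_{B_{1/2}}|u(t)-U^\sharp|$ are as small as we wish if $\varepsilon_0$ is small.*

*Proof.* We use Carleman's similarity principle. Write $u=\Pi(Z_1/Z_2)$ with a smooth unit vector $Z\in\mathbb C^2$. Then $Z_{\bar z}=aZ+MZ$, where $a=Z^*Z_{\bar z}$ and $M=(Z_{\bar z}-aZ)Z^*$. One has $|M|=|\psi[u]|/4$.

By (A2) and Lemma 5 with $\delta=\frac12$, the quantity $\sup_z\int_{B_{3/4}}|M(y)||z-y|^{-1}dy$ is small. A Neumann series for the Cauchy transform gives a matrix $G$ with $G_{\bar z}=MG$, uniformly close to $I$. By Lemma 5, $G$ is bounded in $C^{1-\delta}$. The vector $Y=G^{-1}Z$ satisfies $Y_{\bar z}=aY$, so $w_0=Y_1/Y_2$ is meromorphic.

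By (A2), there are two circles, with radii in $(\frac14,\frac13)$ and $(\frac23,\frac34)$, on which $u$ is uniformly close to one point. Rotate this point to $e_3$. Inside either circle, $\int\operatorname{Jac}u$ is close to $4\pi$. So $u$, and hence $w_0$, has degree one there. Therefore
$$w_0=\frac{p}{z-q}+k(z),\qquad |q|<\tfrac13,$$
with $k$ holomorphic. By Cauchy's formula, $p$ is small and $k,k'$ are small on $B_{1/2}$. Take for $U^\sharp$ the image of $p/(z-q)+k(q)$ under the Möbius map $G(q)$. Freezing $G$ and $k$ at $q$ costs $O(|z-q|^{1-\delta})$ in spherical distance. ∎

### The parameters

Fix a base time $t_0\in[\frac34,T)$. Rotate $\mathbb R^3$ so that the bubble of $u(t_0)$ equals $e_3$ at infinity. We make these choices depend only on $u(t_0)$. Write $v=\Pi(w)$.

Since $R$ is Lipschitz in $x$, Lemma 6 also holds for $v(t)$. By (A3), $v$ moves little in $L^2$. So its bubble is $\Pi(c+p^\sharp/(z-q^\sharp))$ with $c=c(t)$ small and $c(t_0)=0$. For $p,q\in\mathbb C$ put
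$$\zeta=z-q,\quad \lambda=|p|,\quad \ell=|\zeta|+\lambda,\quad g=p/\zeta,\quad U=\Pi(g),\quad d=|v-U| .$$

Determine $p(t),q(t)$ by the conditions $\int\chi(\zeta/\lambda)\,(v-U)\cdot\partial U=0$. Here $\chi\geq0$ is a fixed bump supported in $B_1$, and $\partial$ runs over the four real parameters. After rescaling by $\lambda^\sharp$, the implicit function theorem gives a locally unique solution. It is $C^1$ in $t$ and lies within $O(\lambda(|c|+\lambda^{1-\delta}))$ of $(p^\sharp,q^\sharp)$. Thus $d$ is small, and
$$d\lesssim\ell^{1-\delta}+|c|,\qquad w=g+c+O\big(\ell^{1-\delta}+|c|\lambda/\ell\big)\ \text{ for }|\zeta|\ge\lambda. \tag{7}$$
Differentiating the conditions gives
$$|\dot p|+|\dot q|\lesssim\|v_t\|_{L^2(B_\lambda(q))}. \tag{8}$$

For small $r\ge2\lambda$,
$$\|\nabla v\|_{L^2(r/2\le \ell\le r)}\lesssim\frac\lambda r+r^{1-\delta},\qquad \|\psi\|_{L^2(\ell\le r)}\lesssim r\log\frac{r}\lambda\,\|\nabla\psi\|_{L^2(\ell\le r)}. \tag{9}$$
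The first bound is trivial if $r\lesssim\lambda$. Otherwise apply $\|\nabla\varphi\|_2=2\|\varphi_{\bar z}\|_2$ to a cutoff of $w-c$, and use (7) and Lemma 5.

For the second bound, note that $\psi\cdot v=0$ and that $v$ is close to $U$, which covers a hemisphere on $B_\lambda(q)$. Poincaré's inequality therefore bounds the mean of $\psi$ on that disc by $C\|\nabla\psi\|_{L^2(B_\lambda(q))}$. Now compare means on dyadic discs.

Summing (9) and Lemma 5 over dyadic annuli gives
$$\int_{\ell\le r}\frac{|\nabla v|}\ell\lesssim1,\qquad \int_{\ell\le r}(1+|\nabla v|)(1+|\psi|)\lesssim\lambda^{1-\delta}+r^{2-\delta}, \tag{10}$$
$$\int_{\ell\le r}\frac{d\,|\nabla v||\psi|}\ell\lesssim\lambda^{1-\delta}+r^{2-\delta}+|c|\big(r^{1-\delta}+\|\nabla\psi\|_{L^2(\ell\le r)}\big). \tag{11}$$
None of our estimates requires a lower bound on $\lambda$.

For a small parameter $h$, write $X\lessapprox Y$ if $|X|\le C_\delta h^{-\delta}Y$ for every $\delta>0$. If $\lambda(s)\lessapprox H$, $|t-s|\lesssim H$ and $h\le H\le h^{1/2}$, then
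$$|p(t)-p(s)|+|q(t)-q(s)|\lessapprox H,\qquad |c(t)-c(s)|\lessapprox H^{1/2}. \tag{12}$$
The first bound follows from (8), Lemma 5 on $B_{\sqrt H}(q(s))$, and continuity. For the second, compare the means of $v(t)$ and $v(s)$ on this disc.

Call $\mathcal K$ *collapsing* if $\liminf_{t\uparrow T}\lambda(t)=0$ for each member. Then (12) shows that $q(t)$ has a limit $x_*$, that the bubble's value at infinity has a limit $m_*$, and that
$$\lambda(t)+|q(t)-x_*|\lesssim(T-t)^{1-\delta}.$$
In this case we also allow the base time $t_0=T$, with $m_*=e_3$ and $\lambda(T)=c(T)=0$.

## 4. The equation for the bubble

Throughout this section, $\lambda(t_0)\lessapprox h$ and $q_0=q(t_0)$. Define
$$\omega=\frac1{1+|g|^2},\qquad \Theta=\frac{w}{1+\bar gw}-\omega g,\qquad \nu=\frac1{(1+\bar gw)^2},\qquad Q=\Theta(\Theta+2\omega g).$$
The differential of $\Theta$ is exactly $\nu\,dw-\omega^2dg-Q\,d\bar g$. The function $\Theta$ is smooth, and $|\Theta|\lesssim\omega d$, where $\omega\sim|\zeta|^2/\ell^2$. For a tangent vector $X$ with coordinate $X^w$, we have $|\nu X^w|\lesssim\omega|X|$. By (7),
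$$\Theta=c+O(\ell^{1-\delta}+|c|\lambda/\ell)\quad\text{for }|\zeta|\ge\lambda. \tag{13}$$

In the coordinate $w$, equation (3) reads
$$w_t=\gamma\Big(4w_{z\bar z}-\frac{8\bar ww_zw_{\bar z}}{1+|w|^2}+f^w\Big).$$
Since $\bar g$ is antiholomorphic,
$$\nu w_t=4\gamma\,\partial_z(\nu w_{\bar z})+\frac{8\gamma\,\nu w_{\bar z}w_z(\bar g-\bar w)}{(1+\bar gw)(1+|w|^2)}+\gamma\nu f^w .$$
The middle term is $O(\omega d|\nabla v||\psi|)$. Also $\nu w_{\bar z}=\Theta_{\bar z}+Q\overline{g_z}$ and $\nu w_t=\Theta_t+\omega^2g_t+Q\overline{g_t}$.

Let $K(t,\zeta)$ solve $K_t+\gamma\Delta K=0$ for $\zeta\neq0$. We allow a singularity like $1/\bar\zeta$, which is harmless because $\Theta$ vanishes to second order at $q$. Then $I(t)=\int K(t,z-q(t))\,\Theta\,dz$ satisfies $\dot I=J_1+\dots+J_6$, where
$$J_1=-\int K\omega^2g_t,\qquad J_2=\gamma\int K\nu f^w,\qquad J_3=-\int(\dot q\cdot\nabla K)\Theta,$$
$$J_4=-\int KQ\overline{g_t},\qquad J_5=-4\gamma\int K_zQ\overline{g_z},\qquad |J_6|\lesssim\int|K|\,\omega d\,|\nabla v||\psi| .$$

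Our kernels decay rapidly beyond a scale $\sqrt\sigma$, where
$$h\le H\le h^{1/2},\qquad |t-t_0|\lesssim H,\qquad H^{7/4}\le\sigma\lesssim H.$$
We multiply them by a fixed small radial cutoff, at a negligible cost $O(h^{10})$. All bounds below grow only polynomially in $|\zeta|/\sqrt\sigma$, so we state them for $|\zeta|\lesssim\sqrt\sigma$. There,
$$\lambda+|q-q_0|\lessapprox H\ll\sqrt\sigma,\qquad d+|A|+|\nabla A|\lessapprox H^{1/2}.$$
Put
$$\mathsf D(t)^2=\int_{B_{1/2}}\big(|v_t|^2+|\nabla\psi|^2\big)\big(1+|\zeta|/\sqrt\sigma\big)^{-5}.$$
Then $|\dot p|+|\dot q|\lesssim\mathsf D$. By Lemma 5, $\int\mathsf D\,dt\lessapprox\sigma$ over time intervals of length $\sigma$. From the definitions,
$$|Qg_z|\lesssim d\Big(d+\frac\lambda\ell\Big)\frac\lambda{\ell^2},\qquad |Qg_t|\lesssim\mathsf D\,d\Big(d+\frac\lambda\ell\Big)\frac{|\zeta|}{\ell^2}. \tag{14}$$

### Even kernels

An *even kernel of scale $r$* is an even function $K$ such that $r^2K(r\,\cdot)$ lies in a fixed bounded set of Schwartz space. Take $r=\sqrt\sigma$. In $J_1$, the term $\dot p/\zeta$ of $g_t=\dot p/\zeta+p\dot q/\zeta^2$ drops out by parity. Hence $|J_1|+|J_3|+|J_4|\lessapprox\mathsf DH/\sigma$. Use (10) for $J_2$ and $J_6$, and (14) for $J_5$. If $\lambda\lessapprox\lambda_*$, where $\lambda_*\ge h^2$, we get
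$$|\dot I|\lessapprox\mathsf D\,H/\sigma+H^{1/2}\big(1+\lambda_*\sigma^{-3/2}\big). \tag{15}$$
In particular, $|\dot I|\lessapprox(1+\mathsf D)(H/\sigma)^{3/2}$.

**Lemma 7.** *Let $t_0\le t_1\le t_0+h$ and $t_1<T$. For every even kernel $\varphi$ of scale $r$, where $h^{3/4}\le r\lesssim h^{1/2}$, we have $\int\varphi(\zeta)\Theta(t_1)\lessapprox h^{3/4}$. Also $c(t_1)\lessapprox h^{3/4}$.*

*Proof.* Let $\varphi_0$ be an even kernel of scale $h^{3/4}$ with the same integral as $\varphi$. Since $c(t_0)=0$, we have $\int\varphi_0\Theta(t_0)\lessapprox h^{3/4}$. Put $K=e^{\gamma(t_1-t)\Delta}\varphi$ and $K^0=e^{\gamma(t_0-t)\Delta}\varphi_0$.

Follow each kernel back to the time $t_0-h$. By (15) with $H=h$, its pairing with $\Theta$ changes by $\lessapprox\sum h^{3/2}\sigma^{-1/2}\lesssim h^{3/4}$, where the sum is over dyadic $\sigma\ge h^{3/2}$.

Now let $\sigma=t_0-t\in[h,h^{1/2}]$. The difference $K-K^0$ is even and has integral zero. Its Fourier transform shows that it is $h/\sigma$ times an even kernel of scale $\sqrt\sigma$. By (15) with $H=\sigma$, its pairing changes by $\lessapprox h$ over this range. At $\sigma=h^{1/2}$, the pairing is $\lessapprox(h/\sigma)\sigma^{1/2}=h^{3/4}$. This proves the first claim. For the second, take $r=h^{3/4}$ and use (13). ∎

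### The dipole kernel

Let $h_*=h^{7/4}$, let $G_\sigma=(4\pi\gamma\sigma)^{-1}e^{-|\zeta|^2/4\gamma\sigma}$, and let $\phi=4\nu w_{\bar z}$. Then $|\phi|\lesssim|\psi|$, and $\phi=\psi^1+i\psi^2+o(|\psi|)$ as $w,g\to0$. Define
$$a(t)=-2i\gamma\,\partial_{\bar z}\big(W^1_{t,t_0}+iW^2_{t,t_0}\big)(q_0),\qquad \mathcal B(t)=\gamma\int_{h_*}^{h_*+t-t_0}\!\!\int G_\sigma\,\phi(t_0)\,dz\,d\sigma .$$
The function $\mathcal B$ depends only on $u(t_0)$ and $h$.

**Proposition 8.** *There is a constant $c_0\in\mathbb C$ such that, for $t_0\le t_1\le t_0+h$ with $t_1<T$,*
$$\int_{t_0}^{t_1}\dot p(t)\Big(\log\frac{t_1+h_*-t}{|p(t)|^2}+c_0\Big)dt=\mathcal B(t_1)+\int_{t_0}^{t_1}a(t)\,dt+O(h^{7/4-\delta}). \tag{16}$$

*Proof.* Take $H=h$, $\sigma=t_1+h_*-t$ and $K=e^{-|\zeta|^2/4\gamma\sigma}/\bar\zeta$. For $\zeta\neq0$ we have $K_z=-\pi G_\sigma$, $K_t+\gamma\Delta K=0$, and $|K|\omega\lesssim1/\ell$. By Lemma 7, $c\lessapprox h^{3/4}$.

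*The term $J_1$.* The $\dot q$ part has angular mean zero. So
$$J_1=-\pi\dot p\int_0^\infty\frac{s\,e^{-s/4\gamma\sigma}}{(s+\lambda^2)^2}\,ds=-\pi\dot p\Big(\log\frac\sigma{\lambda^2}+c_0\Big)+O(\mathsf D\,h^{2-\delta}/\sigma).$$

*The term $J_2$.* Put $\mathbf A=A_1+iA_2$. The main part of $f^w$ is $2i(\mathbf A\cdot v)w_z+2i(\bar{\mathbf A}\cdot v)w_{\bar z}$. The remainder in (3) and the $w_{\bar z}$ term contribute $\lessapprox h$. Write $\nu w_z=\Theta_z+\omega^2g_z$. The $\Theta_z$ term contributes $\lessapprox h$, by an integration by parts and (10).

In the last term, $|K\omega^2g_z|\lesssim\lambda/\ell^3$. Replace $v$ by $U$, $\mathbf A$ by $2\partial_{\bar z}W_{t,t_0}(q_0)$, and $K$ by $1/\bar\zeta$. The error is $\lessapprox h+h^{3/2}\sigma^{-1/2}$. Only the part $\omega\bar g(\mathbf A^1+i\mathbf A^2)$ of $\mathbf A\cdot U$ survives angular integration. Since $\int\omega^3\lambda^2|\zeta|^{-4}=\pi/2$, it contributes exactly $\pi a(t)$.

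*The term $J_3$.* Split $\nabla K$ with a radial cutoff at $|\zeta|\sim h^{3/4}$. The outer part is a sum of $O(|\log h|)$ even kernels, so Lemma 7 applies. For the inner part, use $|\Theta|\lesssim\omega d$ on $|\zeta|\le\lambda$ and (13) elsewhere. The constant $c$ in (13) contributes only $O(\mathsf D|c|)$, because $K_{\bar z}$ has angular mean zero and $\|K_z\|_1\lesssim1$. Thus $J_3\lessapprox\mathsf Dh^{3/4}$.

*The term $J_4$.* Up to an error $O(\mathsf D\int d\,\lambda/\ell^3)\lessapprox\mathsf Dh^{3/4}$, it equals $-\dot{\bar p}\int_{|\zeta|>\lambda}K\Theta^2/\bar\zeta$. The constant $c^2$ integrates to zero against $K/\bar\zeta$. By (13), the rest is $\lessapprox\mathsf Dh$.

*The terms $J_5$ and $J_6$.* By (7) and (14), $J_5\lessapprox h^{7/4}/\sigma$. By (11), $J_6\lessapprox h+\mathsf Dh^{3/4}$.

All these errors have time integral $\lessapprox h^{7/4}$.

*The endpoints.* At $\sigma=h_*$, oddness of $K$ and (13) give $\int K\Theta\lessapprox h_*+|c|\lambda^{1-\delta}\lessapprox h^{7/4}$, at any time in the window. This bounds $I(t_1)$. For $I(t_0)$, integrate $\partial_\sigma K=-4\pi\gamma\,\partial_{\bar z}G_\sigma$ from $\sigma=h_*$, and use $4\Theta_{\bar z}=\phi-4Q\overline{g_z}$. Bounding the $Q$ term as in $J_5$ gives $I(t_0)=\pi\mathcal B(t_1)+O(h^{7/4-\delta})$. ∎

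## 5. Two regimes of collapse

Both theorems rest on the following statement, proved in Sections 5–7.

**Proposition 9.** *Almost surely there is no simple interior singular point $x_*$, of degree $\pm1$, such that the noise is nondegenerate at $(x_*,m_*,\pm)$.*

Suppose this fails. After a reflection, the degree is $+1$. By Section 2, a parabolic rescaling with rational parameters near $(x_*,T)$ satisfies (A1)–(A3). There are countably many such rescalings. By Egorov's theorem, we obtain an event $\mathcal K$ of positive probability whose rescaled solutions form an admissible collapsing family. We may assume that $(x_*,m_*)$ stays in a compact set on which the noise is nondegenerate.

Centre $N$ and $F$ at $(x_*,T)$.

**Lemma 10.** *Take members of $\mathcal K$, radii $r=r_n\to0$ and numbers $\kappa=\kappa_n$ such that*
$$N(\rho r)+F(\rho r)\lesssim\rho^s\kappa\qquad(1\le\rho\le1/8r)$$
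*for some fixed $s<2$. Along a subsequence, $\Psi_n$ converges to an affine function $\Psi$ of space alone. It is constant if $s<1$.*

*Let $p,a,\mathcal B$ have base time $t_0=T-r^2$, and let $h\in[r^2,2r^2]$. Then, uniformly for $t\in[t_0,T)$,*
$$\mathcal B(t)=(t-t_0)\big(\gamma\kappa\Psi(0)-a(T)\big)+o(\kappa h), \tag{17}$$
$$p(t)\log\frac h{|p(t)|^2}=-\int_t^T\big(\gamma\kappa\Psi(0)+a(t')-a(T)\big)dt'+o(\kappa h). \tag{18}$$
*Moreover, $\|\dot p\|_{L^2(t_0,T)}=o(\kappa h^{1/2})$, and this last bound holds for any base time.*

*Proof.* By (9), Lemma 4 applies for every $\rho$. The limit is an ancient solution of growth order $s$, so interior derivative estimates give its form. The bound on $\dot p$ follows from (8) and Lemma 4(b).

Pass to a subsequence along which the frames converge. Let $v^T$ have base time $T$, so that $u(t_0)=R_{t_0,T}v^T(t_0)$. Differentiating and using (2), we see that the rescaling of $\kappa^{-1}(\phi(t_0)+a(T)/\gamma)$ converges to $\Psi$ weakly in $L^2_{\rm loc}$. Lemma 3 bounds its growth polynomially. The heat flow fixes affine functions, so (17) follows.

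In (16), write the logarithm as $\log(h/|p|^2)+\log((t_1+h_*-t)/h)$. By Cauchy–Schwarz, the second summand and $c_0$ contribute $o(\kappa h)$. Also
$$\dot p\log\frac h{|p|^2}=\frac d{dt}\Big(p\log\frac h{|p|^2}\Big)+O(|\dot p|).$$
Subtract (16) at $t_1=t$ from its limit as $t_1\uparrow T$. Since $\kappa\gtrsim h^{1/2}$, this gives (18). ∎

After passing to a subevent of positive probability, one of the following holds on $\mathcal K$.

- **Regime I:** $\sup_r r^{-s}N(r)=\infty$ for some fixed $s\in(0,1)$.
- **Regime II:** $N(r)\lesssim r^{1-\delta}$ for every $\delta>0$, with uniform constants.

We condition only at rational times. After discarding a null set, two noise paths that agree up to such a time $t_0$ give the same $u(t_0)$. They therefore have the same frame and the same $p(t_0)$, $q_0$ and $\mathcal B$. Suppose the past up to $t_0$ has a continuation in $\mathcal K$ with $T-t_0$ small. Then, given this past, $a$ is a planar Brownian motion with uniformly nondegenerate covariance.

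## 6. Regime I has probability zero

Call a dyadic radius $r$ a *record* if $r^{-s}N(r)$ is at least $1$ and at least its value at every larger dyadic radius. Every member has arbitrarily small records.

Along records tending to $0$, Lemma 10 applies with $\kappa=N(r)$, and $\Psi$ is a constant of modulus one. Hence $N(r/2)/N(r)\to1$. So below a uniform radius, $r/2$ is a record whenever $r$ is.

Pass to a subevent of positive probability with a common small record. Then $N(r)=r^{o(1)}$ and $F=o(N)$ uniformly. Lemma 10 now applies at all small radii, with $\kappa=N(r)$ and $|\Psi|=1$. By (18), the bubble scale at time $T-h$ is $(1+o(1))|\gamma|\kappa h/|\log h|$. We obtain, for $t_0\le t_1\le t<T$ and as $T-t_0\to0$,
$$\begin{gathered}|p(t_1)|=(T-t_1)^{1+o(1)},\qquad \frac{p(t)}{p(t_1)}=\frac{T-t}{T-t_1}+o(1),\\ \|\dot p\|_{L^2(t_1,T)}=o(1)\,\frac{|p(t_1)|\,|\log(T-t_1)|}{(T-t_1)^{1/2}}.\end{gathered} \tag{19}$$
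Lemma 10 gives this first for the base time $t_1$. Changing to the base time $t_0$ changes $v$ by a rotation about $e_3$ and by $o(1)$. So it multiplies $p$ by a constant phase and by $1+o(1)$, and (19) persists.

**Lemma 11.** *Let $u,\tilde u\in\mathcal K$ satisfy $u(t_0)=\tilde u(t_0)$, with $T-t_0$ and $\tilde T-t_0$ in $(\frac34h,h]$. Suppose $a(t)-\tilde a(t)=\eta h^{-1/2}(t-t_0)$, where $\eta\in\mathbb C$ and $|\eta|\ge h^{1/10}$. Then*
$$|T-\tilde T|=h^{3/2+o(1)}|\eta|\qquad(h\to0).$$

*Proof.* Assume $T\le\tilde T$. By (2), $\eta\lessapprox1$. Let $t_*$ be the first time after $t_0$ at which $|\tilde p/p-1|=\frac1{10}$ or $T-t=h^2$. Put
$$\tau_*=T-t_*,\qquad L=|\log h|,\qquad Y=\frac{p-\tilde p}{\eta h^{3/2}}.$$
Subtract the two equations (16) and integrate by parts. The term $\mathcal B$ cancels, and on $[t_0,t_*]$
$$\Lambda(t)Y(t)+\int_{t_0}^tk(t-t')Y(t')\,dt'=\Phi(t)+\Gamma(t)+O(h^{1/8}). \tag{20}$$
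Here
$$\Lambda=\log\frac{h_*}{|p|^2}+c_0,\qquad k(t)=\frac1{t+h_*},\qquad \Phi=\frac{(t-t_0)^2}{2h^2},$$
while $\Gamma(t_0)=0$ and $|\dot\Gamma|\lesssim|Y|(|\dot p|+|\dot{\tilde p}|)/|p|$.

Let $I=[s',s'']\subset[t_0,t_*]$, with $(T-s')/(T-s'')$ bounded. Use the norm $\|Y\|_I^2=(T-s')^{-1}\int_I|Y|^2$. By (19),
$$\operatorname{osc}_I\Lambda=O(1),\qquad \operatorname{osc}_I\Gamma=o(L)\|Y\|_I .$$
Set $\mathcal L_IY=\Lambda(s')Y+\int_{s'}^tk(t-t')Y(t')dt'$. The kernel $k(|t|)$ is a positive mixture of the kernels $e^{-\mu|t|}$, so it is positive definite. Also $\operatorname{Re}\Lambda\ge L/5$. Hence
$$\operatorname{Re}\langle\mathcal L_IZ,Z\rangle_I\ge\tfrac L5\|Z\|_I^2\quad\text{for all }Z. \tag{21}$$

*Step 1: the initial interval.* Take $s'=t_0$. Since $\Phi$ vanishes at $t_0$ and $|\dot\Phi|\le 1/h$,
$$\mathcal L_I\Phi=\big(\Lambda(t_0)+\log(h/h_*)\big)\Phi+O(1).$$
The bracket is $(1+o(1))L$. So (20) and (21) give
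$$\|Y-\Phi/L\|_I=o(1/L). \tag{22}$$

It follows that $\tau_*/h\to0$. Otherwise, along a sequence, we could take $s''=t_*$. By (19), $(p-\tilde p)/p(t_0)$ is uniformly close to a bounded multiple of $(t-t_0)/h$, and it is bounded away from zero at $t_*$. Thus $\|p-\tilde p\|_I\gtrsim h^{1+o(1)}$, which contradicts (22).

*Step 2: propagation.* Put $\tau_j=2^{J-j}\tau_*$, with $J$ chosen so that $\tau_0\in(h/4,h/2]$. Then $J\to\infty$ and $J\le\log_2(1/h)$. Let $s_j=T-\tau_j$ and $I_j=[s_j,s_{j+2}]$ for $j\le J-2$. Let $Y_j$ be the mean of $Y$ on $I_j$, and set
$$e_j=\|Y-Y_j\|_{I_j},\qquad X_j^2=\tau_j\int_{t_0}^{s_j}\frac{|Y(t)|^2}{(T-t)^2}\,dt .$$
For $t'<s_j$ and $t\in I_j$,
$$0\le k(t-t')-k(T-t')\le\frac{\tau_j}{(t-t')(T-t')}.$$
By Hilbert's inequality, the part of the integral in (20) over $t'<s_j$ is a constant plus $O(X_j)$ in $\|\cdot\|_{I_j}$. Similarly, $\mathcal L_{I_j}1$ is a constant plus $O(1)$, and $\Phi$ is a constant plus $O(2^{-j})$.

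Pair (20) with $Y-Y_j$, which annihilates constants. By (21),
$$e_j\le o(1)(|Y_j|+X_j)+C(2^{-j}+h^{1/8})/L.$$
From the definitions,
$$|Y_{j+1}-Y_j|\le C(e_j+e_{j+1}),\qquad X_{j+1}^2\le\tfrac12X_j^2+C(|Y_j|+e_j)^2 .$$

Fix a small $\theta>0$, and then a large $j_1$. For small $h$, (22) gives $|Y_{j_1}|\sim1/L$ and $X_{j_1}\lesssim1/L$, with absolute constants. The three inequalities now give, by induction on $j>j_1$,
$$X_j\le C|Y_j|,\qquad e_j\le\theta|Y_j|,\qquad |Y_j/Y_{j-1}-1|\le\theta .$$
The induction closes because $L|Y_j|\gtrsim(1-\theta)^{j-j_1}\ge h^{2\theta}$, which is much larger than $2^{-j}+h^{1/8}$. Since $\theta$ is arbitrary,
$$|Y_{J-2}|=h^{o(1)},\qquad e_{J-2}=o(|Y_{J-2}|). \tag{23}$$

*Step 3: conclusion.* By (19) and (23), $h^{3/2+o(1)}|\eta|\lesssim\tau_*^{1+o(1)}$. So $\tau_*>h^2$, and therefore $|\tilde p/p-1|=\frac1{10}$ at $t_*$. On $I_{J-2}$, (19) gives
$$p(t)-\tilde p(t)=p(t_*)\frac{T-t}{\tau_*}-\tilde p(t_*)\frac{\tilde T-t}{\tilde T-t_*}+o(|p(t_*)|).$$
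By (23), this affine function is constant up to $o(|p(t_*)|)$. Its slope gives $\tilde p(t_*)/p(t_*)=(\tilde T-t_*)/\tau_*+o(1)$. Hence $\tilde T-T=(\frac1{10}+o(1))\tau_*$. Its size gives $|p(t_*)|=h^{3/2+o(1)}|\eta|$. Finally, $\tau_*=h^{o(1)}|p(t_*)|$. ∎

**The probability estimate.** Let $h$ be small and dyadic. Partition $\mathcal K$ into the events
$$\mathcal K_{t_0}=\mathcal K\cap\{T-t_0\in(\tfrac34h,h]\},\qquad t_0\in\tfrac h4\mathbb Z .$$
Fix a past up to $t_0$ that has a continuation in $\mathcal K_{t_0}$. The Gaussian variable $\xi=h^{-1/2}a(t_0+h)\in\mathbb C$ has bounded density. Write the future noise as its conditional expectation given $\xi$ plus an independent remainder, and fix the remainder. Changing $\xi$ by $\eta$ changes $a$ by $\eta h^{-1/2}(t-t_0)$.

Consider an $h^{1/10}$-separated set of values of $\xi$ leading to $\mathcal K_{t_0}$. By Lemma 11, their blow-up times are $h^{8/5+o(1)}$-separated and lie in an interval of length $h^{3/2-o(1)}$. So the set has at most $h^{-1/10-o(1)}$ points. Covering by discs of radius $h^{1/10}$ gives
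$$\mathbb P(\mathcal K_{t_0}\mid\mathcal F_{t_0})\le h^{1/10-o(1)}.$$

It remains to count, along one path, the times $t_0$ at which this conditional probability is nonzero. We may have restricted $T$ on $\mathcal K$ to a fixed interval so short that the $o(1)$ in the first formula of (19) is at most $\frac1{100}$.

Suppose $t_0<t_0'$ are two such times. Continuations in $\mathcal K_{t_0}$ and $\mathcal K_{t_0'}$ have the same $p(t_0)$. So (19) gives $t_0'-t_0\le h^{0.98}$. There are thus $O(h^{-0.02})$ such times, and
$$\mathbb P(\mathcal K)=\mathbb E\sum_{t_0}\mathbb P(\mathcal K_{t_0}\mid\mathcal F_{t_0})\le h^{0.08-o(1)}\to0 .$$

## 7. Regime II has probability zero

We show that in this regime the past predicts the future noise too accurately. Define
$$F^*(r)=\sup_{r'\le1/8}F(r')\min\{(r/r')^{1/2},(r/r')^{3/2}\}.$$
Then $F^*\ge F$ and $F^*(\rho r)\le\max(\rho^{1/2},\rho^{3/2})F^*(r)$.

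**Lemma 12.** *In Regime II, $N\lesssim F^*$.*

*Proof.* Use the base time $T$, and put $M(t)=\int\nabla\partial_{\bar z}G_{T-t}(\zeta)\,\Theta\,dz$. On $[T-h,T-h/2]$, Lemma 3 and (8) give $\int\mathsf D\,dt\lessapprox h^{3/2}$ and $\lambda\lessapprox h^{3/2}$. The kernel $h\nabla\partial_{\bar z}G_{T-t}$ is even of scale $\sqrt h$. By (15), $M$ changes by $\lessapprox h^{1/2}$ on this interval. So $M$ is uniformly bounded. Integrating by parts and using (14), we obtain
$$\int\nabla G_{T-t}\,\phi(t)\,dz=O(1). \tag{24}$$

Suppose the lemma fails. Then there are members of $\mathcal K$ and numbers $\varepsilon_n>0$ for which
$$\sup_r\frac{N(r)}{F^*(r)+\varepsilon_nr^{1/2}}$$
is finite but tends to infinity. Choose $r_n$ attaining half of this supremum, and put $\kappa_n=N(r_n)$. Then $r_n\to0$, $\kappa_n/r_n\to\infty$, and
$$N(\rho r_n)\le2\max(\rho^{1/2},\rho^{3/2})\kappa_n .$$
Lemma 10 gives a nonzero affine limit $\Psi$. Letting $\rho\to0$ shows that $\Psi(0)=0$. At $t=T-r_n^2$, (24) says that $(\kappa_n/r_n)(\nabla\Psi+o(1))$ is bounded. So $\nabla\Psi=0$, a contradiction. ∎

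Lemma 10 therefore applies with $\kappa=F^*(r)$, and every limit has $\Psi(0)=0$. By (17) and (18), whenever $T-t_0\in(h/2,h]$,
$$a(T)=Z_1+o\big(F^*(\sqrt h)\big),\qquad \frac1h\int_{t_0}^T\big(a(t)-a(T)\big)dt=Z_2+o\big(F^*(\sqrt h)\big). \tag{25}$$
Here $Z_1=-\frac2h\mathcal B(t_0+\frac h2)$ and $Z_2=-\frac1hp(t_0)\log\frac h{|p(t_0)|^2}$ depend only on $u(t_0)$ and $h$.

Fix a large integer $b$, and put $h_j=b^{-j}$. For large $n$ and $t^*\in h_n\mathbb Z\cap[1,2]$, consider the event
$$\mathcal K^*=\mathcal K\cap\{t^*-h_n<T\le t^*\}.$$
Let $s_k=t^*-h_k$ for $0\le k\le n$, and let $s_{n+1}=t^*$. The variables
$$S_k=1+h_k^{-1/6}[W]_{C^{1/3}([s_k,s_{k+1}];C^2)},\qquad 0\le k\le n,$$
are independent. By Brownian scaling, their moments are bounded independently of $k$ and $b$.

Call $j$ *good* if $S_k\le b^{(1+|k-j|)/20}$ for all $k$. The number $\mathcal N$ of indices that are not good is at most $40\sum_k\log_bS_k$. Hence $\mathbb E\,b^{8\mathcal N}\le\prod_k\mathbb ES_k^{320}\le C^n$, and
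$$\mathbb P(\mathcal N\ge n/5)\le C^nb^{-8n/5}. \tag{26}$$

Let $j<n$ be good. The oscillation of $W$ on $[s_{j+1},t^*]$ is at most
$$\sum_{k>j}h_k^{1/2}S_k\le Cb^{-2/5}h_j^{1/2}.$$
If $h_{i+1}<r^2\le h_i$ with $i<n$, or if $r^2\le h_n$ and $i=n$, then on $\mathcal K^*$
$$F(r)\le r+r^{2/3}\sum_{k\ge i-1}h_k^{1/6}S_k\le C_b\,r^{2/3}h_i^{1/6}\,b^{|i-j|/20}.$$
Therefore $F^*(h_j^{1/2})\le C_bh_j^{1/2}$.

Apply (25) with $t_0=s_j$ and $h=h_j$. For good $j\ge j_0(b)$, the vector
$$\Big(h_j^{-1/2}a(s_{j+1}),\ \ h_j^{-3/2}\int_{s_j}^{s_{j+1}}\big(a(t)-a(s_{j+1})\big)dt\Big)\in\mathbb C^2$$
lies within $Cb^{-2/5}$ of a point determined by the past up to $s_j$. Given that past, this vector depends only on the increments of $W$ on $[s_j,s_{j+1}]$. It is Gaussian, with density bounded independently of $b$. So these increments must lie in a set of probability at most $Cb^{-8/5}$.

Let $\mathcal J\subset[j_0,n-1]$ be a set of indices. By successive conditioning, the probability that $\mathcal K^*$ occurs and all $j\in\mathcal J$ are good is at most $(Cb^{-8/5})^{|\mathcal J|}$.

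If $\mathcal N<n/5$ and $n$ is large, at least $3n/4$ of these indices are good. Summing over $\mathcal J$ and using (26) gives $\mathbb P(\mathcal K^*)\le C^nb^{-6n/5}$, with $C$ independent of $b$. There are at most $2b^n$ values of $t^*$, so
$$\mathbb P(\mathcal K)\le2\big(Cb^{-1/5}\big)^n\to0$$
if $b$ is large. Both regimes contradict $\mathbb P(\mathcal K)>0$, and Proposition 9 is proved. ∎

## 8. Proofs of the theorems

**Proof of Theorem 1.** Proposition 9 excludes mass $4\pi$, and masses are multiples of $4\pi$. For the noise $\varepsilon W$, we have $R\to I$ in $C([0,t];C^2)$ in probability as $\varepsilon\to0$. By (5), with probability tending to one, the energy stays below a fixed number less than $8\pi$ up to time $\min(t,T)$. On that event $T>t$ almost surely. ∎

**Proof of Theorem 2.** By uniqueness the solution is equivariant. The singular set is finite and rotation invariant, so only the origin can be singular. The nonconstant equivariant harmonic maps of finite energy are $w=\mu z$ and $w=\mu/\bar z$, and each has energy $4\pi$.

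We first show, pathwise, that the origin can only be a simple singular point. For the corotational heat flow this is known [vdH, K].

Suppose the mass is at least $8\pi$. Take the times $t_n$ of Section 2 and fix $0<\varepsilon_1\ll\varepsilon_0$. Choose $r_n$ with $E(u(t_n);B_{r_n})=4\pi+\varepsilon_1$. Then $r_n^2=o(T-t_n)$. Put
$$u_n(z,t)=u(r_nz,t_n+r_n^2t),\qquad 0\le t<2 .$$
By the energy identity and symmetry, $u_n(0)$ subconverges to an equivariant harmonic map $U_\infty$, with concentration only at the origin. Since $E(U_\infty)\le4\pi$, exactly $4\pi$ concentrates and $E(U_\infty;B_1)=\varepsilon_1$.

The dissipation of $u_n$ tends to zero. By (6), after a reflection if necessary, the $u_n$ with $n$ large form an admissible family. Also $u_n(1)\rightharpoonup U_\infty$ in $H^1$.

Take the base time $t_0=1$. Since $U_\infty$ has small oscillation on $B_1$, Lemma 6 gives $\lambda_n(1)\to0$. By equivariance $q_n(1)=O(\lambda_n(1))$. Lemma 6 also shows that the bubble's value at infinity tends to $U_\infty(0)$. By the list of equivariant harmonic maps, the bubble and $U_\infty$ then have opposite orientations. So in the limiting frame, $U_\infty=\Pi(\mu\bar z)$ with $\mu\ne0$.

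Fix a small $h$ and let $n\to\infty$ in (16), with $t_1=1+h$. By (8), $\|\dot p_n\|_{L^2}\to0$ and $p_n\to0$ uniformly. So the left side tends to zero, by the integration by parts in the proof of Lemma 10. The rescaled noise tends to zero, and $\phi_n(1)\rightharpoonup4\mu$. We obtain $4\gamma\mu h=O(h^{7/4-\delta})$, which is false for small $h$.

So a singularity at the origin is simple, and its bubble is equivariant. Either $m_*=e_3$ and the degree is $-1$, or $m_*=-e_3$ and the degree is $+1$. In both cases, the vectors in the nondegeneracy condition have horizontal coordinates $\pm2i\,\partial_z(b_k^1+ib_k^2)(0)$, and these span $\mathbb C$. Proposition 9 gives $\mathbb P(T<\infty)=0$. ∎
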